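# Glauber dynamics of the planar Ising magnetization field: scaling limit and universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Camia, Garban and Newman constructed and studied the scaling limit $\Phi^\infty$ of the critical planar Ising magnetization. We prove that the stationary Glauber dynamics of this model also has a scaling limit.

- (i) After a deterministic rescaling of time, the magnetization field converges, along the full sequence of meshes, to a mixing reversible Markov process whose one-time marginal is $\Phi^\infty$.
- (ii) The limit is the same for all attractive, reversible, finite-range flip rates, among them heat-bath and Metropolis.
- (iii) The limit is rotation invariant and self-similar. Its Dirichlet form is given by a formula involving only the law of $\Phi^\infty$.

## 1 Introduction

### 1.1 Overview

Let $\mu$ be the critical Ising measure on $\mathbb Z^2$. By [CGN1], the field $a^{15/8}\sum_x\sigma_x\delta_{ax}$ converges as $a\to0$ to a conformally covariant random distribution $\Phi^\infty$. The sequel [CGN2] shows that $\Phi^\infty$ has tails $e^{-cx^{16}}$, and constructs its perturbation by a magnetic field of order $a^{15/8}$.

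These results describe a single instant. For the evolution under local spin flips, the dynamic scaling hypothesis [HH] makes three predictions.

1. On a time scale of about $a^{-z}$, the field has a nontrivial **scaling limit**.
2. The limit is **universal**: it does not depend on the flip rule.
3. The limit has **more symmetry** than the lattice.

Simulations support this picture, with $z\approx2.17$ [NB]. The rigorous literature concerns relaxation rates. The inverse spectral gap is polynomial [LS], its exponent is at least $2$ [MSW], and the infinite-volume dynamics relaxes at a polynomial rate [Hu]. Dynamical scaling limits are known for Kac interactions [MW] and for percolation [GPS]. For the nearest-neighbour Ising model there is no candidate equation and no conjectured exact value of $z$.

We prove the three predictions for stationary attractive dynamics, without computing $z$. The closest analogues are the uniqueness theorems for diffusions on fractals [BBKT, MY], though the mechanism here is different.

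### 1.2 Main statements

Flip rates $c_x(\sigma)>0$ are *admissible* if they are translation invariant, have finite range, satisfy detailed balance for $\mu$, and are attractive. The last condition means that the rate of $-\to+$ increases with the other spins, and that the rate of $+\to-$ decreases.

Let $\sigma(t)$ be the stationary dynamics on $\mathbb Z^2$. Let $t_a$ be the time at which the autocorrelation of the total spin of $[0,1/a]^2$ equals $1/2$. Set
$$\Phi^a_t=a^{15/8}\sum_x\sigma_x(t\,t_a)\,\delta_{ax}.$$

**Theorem 1.1.** *There are a number $z\in[7/4,\infty)$ and a stationary reversible Markov process $(\Phi_t)$, mixing and continuous in probability, with $\Phi_0\overset{d}{=}\Phi^\infty$, such that the following holds for all admissible rates.*

*(i) As $a\to0$, the finite-dimensional distributions of $(\Phi^a_t)$ converge to those of $(\Phi_t)$.*

*(ii) For every $\lambda>0$, $t_{a/\lambda}/t_a\to\lambda^z$. In particular $t_a=a^{-z+o(1)}$.*

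*(iii) For every $\lambda>0$ and every isometry $O$ of the plane, the process $\lambda^{1/8}\Phi_{\lambda^zt}(\lambda Ox)$ has the law of $\Phi_t(x)$.*

The limit can be described statically. Let $D(x,r)$ be the disc of centre $x$ and radius $r$. For $u\in L^2(\Phi^\infty)$ put
$$\mathcal D_r(u)=\int_1^2ds\int_{\mathbb R^2}\frac{dx}{r^2}\;\mathbb E\,\mathrm{Var}\big(u\,\big|\,\Phi^\infty\text{ outside }D(x,sr)\big).$$

**Theorem 1.2.** *Let $\mathcal E^\infty$ be the Dirichlet form of $(\Phi_t)$, equal to $+\infty$ off its domain. Let $u_0$ be any nonconstant function in the domain. Then for every $u\in L^2(\Phi^\infty)$,*
$$\mathcal E^\infty(u)=\mathcal E^\infty(u_0)\,\lim_{r\to0}\frac{\mathcal D_r(u)}{\mathcal D_r(u_0)}.$$

*Remark 1.3.* We do not determine $z$. Nor do we treat convergence in path space, nonstationary initial conditions or nonattractive rates.

### 1.3 Brief outline of proofs

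- Section 2 is static. The magnetization field screens boundary conditions, and large averages of any local function are proportional to it. We also build a coarse-graining, given which the spins mix uniformly.
- Section 3 shows that the time scale of the local Poincaré inequality is the one on which the magnetization moves. Hidden slow quantities are excluded by comparing dynamics in near-critical magnetic fields.
- Section 4 shows that subsequential limits of the energy are local in space.
- Section 5 is the heart of the proof. An attractive dynamics has a Hodge Laplacian whose resolvent preserves positivity. Perturbing the rates in both directions, we show that its invariant sets are also invariant under block resampling. This gives a Perron–Frobenius statement.
- Section 6 deduces that, for small $r$, the ratio of $\mathcal D_r(u)$ to any limiting energy does not depend on $u$. Since $\mathcal D_r$ knows nothing about the lattice or the rates, both theorems follow.

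## 2 Static estimates

### 2.1 Notation and known results

Write $\Lambda_r=[-r,r]^2\cap\mathbb Z^2$, and $\lambda S$ for the concentric dilate of a square or disc. Rounding is ignored. A function is *supported* in $S$ if it depends only on $\sigma_S$. Put
$$P_Sf=\mu(f\mid\sigma_{S^c}),\qquad \mathrm V_S(f)=\|f-P_Sf\|^2 .$$
A superscript $\xi$ denotes a boundary condition. For a measure $\nu$, let $\nu_h$ be the probability measure proportional to $e^{h\cdot\sigma}\nu$.

Limits are taken along ultrafilters. A *scale* is a countable family of lengths $\rho$ tending to infinity along an ultrafilter. All objects may depend on the index, which we omit. Bounded families in Hilbert spaces, modulo null families, form a Hilbert space, the *ultraproduct*. An ultraproduct of $L^2$ spaces is an $L^2$ space, with order operations computed termwise [He]. An approximation property valid for all scales and all families holds uniformly, by contradiction.

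Once a scale is fixed, a planar set $S$ stands for $\rho S\cap\mathbb Z^2$. For $g$ bounded, compactly supported and Riemann integrable, set $\Phi(g)=\rho^{-15/8}\sum_y g(y/\rho)\sigma_y$. A *cylinder function* is a polynomial in variables $\tanh\Phi(g)$ with $g\ge0$. It is a difference of increasing cylinder functions.

Let $\mathbf H$ be the ultraproduct of $L^2(\mu)$. Let $\mathbf M\subset\mathbf H$ be the closure of the cylinder functions, and $\mathbf M(U)$ the closure of those with test functions supported in $U$. By [CGN1], $\mathbf M$ is identified with $L^2(\Phi^\infty)$.

We use the FKG inequality and five known facts.

**(F1) Mixing** [DHN]. If $S\Subset S'$, the laws of $\sigma_S$ under any two boundary conditions outside $S'$ have bounded relative density. For $\Lambda_r\subset\Lambda_R$ with $R\ge2r$, the density is at most $1+C(r/R)^{1/8}$. Indeed, FKG reduces this to constant boundary conditions on the annulus, and $Z^{+-}/Z^{++}$ is the wired FK probability of no crossing. Consequently, for $u,u'$ supported in squares of side $\ell$ at distance $n\ell\ge\ell$,
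$$|\mathrm{Cov}(u,u')|\le Cn^{-1/4}\|u\|_1\|u'\|_1.\tag{2.1}$$

**(F2) Corridors** [LS, Theorem 2]. Take a rectangle of aspect ratio $n$ with arbitrary boundary spins. Changing the spins at the two ends changes the law of the middle cross-section by at most $Ce^{-cn}$ in total variation.

It follows that, for large $n$, the partition function $Z(\xi,\zeta)$ with ends $\xi,\zeta$ factorizes up to a factor $1+O(e^{-cn})$. To see this, write $Z(\xi,\zeta)=Z(\xi,s)Z(s,\zeta)/\mathbb P(s\mid\xi,\zeta)$. Then evaluate a cross-ratio at a middle configuration $s$ whose four probabilities nearly agree.

**(F3) Correlations.** For even $k$, locally uniformly in distinct points [CHI],
$$\rho^{k/8}\mu\Big(\prod_{i\le k}\sigma_{\rho x_i}\Big)\to c^k\Big(\sum_{\epsilon_i=\pm1,\ \sum\epsilon_i=0}\ \prod_{i<j}|x_i-x_j|^{\epsilon_i\epsilon_j/2}\Big)^{1/2}.$$
Correlations under $\mu$ are bounded by their Wick sums [Ne]. In a square with any boundary condition they are bounded by $C^k\prod d_i^{-1/8}$, where $d_i$ is the distance to the other points and the boundary. The variables $\Phi(g)$ have bounded exponential moments of all orders [CGN1]. So does the overlap $\rho^{-7/4}\sum_{y\in S}\sigma_y\sigma'_y$ of independent configurations, uniformly in boundary conditions [CSZ, Section 8].

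**(F4) Circuits** [CJN, Section 3]. Let $b$ be a square. Under $\mu$ tilted by $e^{A\Phi(1_{3b})}$, the probability of a plus circuit in $2b\setminus b$ tends to $1$ as $\rho\to\infty$ and then $A\to\infty$.

**(F5) Disagreement** [AHP, Sections 3 and 4]. Extend configurations to midpoints of edges, giving an FK-open edge its spin and a closed edge the value $0$. Sample independently from $\nu^-$ and $\nu^+$, which have the same external field and ordered boundary conditions. Let $\mathcal C$ be the disagreement cluster of the boundary. It is stochastically largest for the boundary conditions $(-,+)$. The swap symmetry gives $2\mathbb P(y\in\mathcal C)=\nu^+(\sigma_y)-\nu^-(\sigma_y)$. Together with FKG it also gives
$$\|\nu^+-\nu^-\|_{TV(S)}\le\mathbb P(\mathcal C\cap S\ne\emptyset)\le1-\frac{\varphi_-}{\varphi_+},\qquad\varphi_\pm=\frac{\nu^+(\sigma_S\equiv\pm)}{\nu^-(\sigma_S\equiv\pm)}.$$

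### 2.2 Screening

Let $D$ be a square or disc, $U\Subset D$ a concentric annulus, and $I$ the hole of $U$. For $y\in U$ we observe $h_y=t\sigma_y+W_y(t)$, where the $W_y$ are independent Brownian motions. If $\sigma$ has law $\nu$, its conditional law is $\nu_h$.

Write $\mathbb E_0$ for expectation under pure noise, and put $Z(\sigma)=e^{h\cdot\sigma-t|U|/2}$. The law of $h$ has density $\nu(Z)$, and $\mathbb E_0[Z(\sigma)Z(\sigma')]=e^{t\sigma\cdot\sigma'}$. Boundary conditions are imposed outside $D$. By (F1), it does not matter which of them is used to generate $h$.

Huang and Xia [HX] use this observation to show that $\Phi^\infty$ determines the interfaces, building on [DHX]. The next two lemmas are variants of their estimates. We give proofs because we need uniformity in the boundary condition, and bounded fields.

**Lemma 2.1.** *Given $\varepsilon>0$ there is $A$ such that, for large $\rho$, some $t\le A\rho^{-7/4}$ satisfies $\mathbb E\sup_{\xi,\xi'}\|\mu_h^\xi-\mu_h^{\xi'}\|_{TV(I)}\le\varepsilon$.*

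**Lemma 2.2.** *Let $t\le A\rho^{-7/4}$, and let a bar denote averaging over the pieces of a grid of mesh $\eta$. As $\rho\to\infty$ and then $\eta\to0$, the quantities $\nu_h(G)$, $\nu(G\mid\bar h)$ and $\nu_{\bar h}(G)$ differ by $o(1)$ in probability. This is uniform in $|G|\le1$ and $\nu\in\{\mu,\mu^\xi\}$.*

**Proposition 2.3.** *Let $u$ be supported in $D$ and bounded in $L^1$. For all but countably many $\lambda>1$, we have $P_{\lambda D}u\in\mathbf M(U)$ for every neighbourhood $U$ of $\partial(\lambda D)$.*

**Proof of Lemma 2.1:**

*Step 1.* Let $b$ be a square of large lattice side $\ell$. Let $\nu^\pm$ be as in (F5), with no field and no boundary in $5b$. Put $X=\ell^{-15/8}|\mathcal C\cap3b|$, which has bounded second moment by (F5). We claim that
$$\mathbb P(\mathcal C\cap b\ne\emptyset)\le\varepsilon+C_\varepsilon\mathbb EX.\tag{2.2}$$

Suppose that $\mathbb EX\to0$, and let $M=\ell^{-15/8}\sum_{3b}\sigma_y$. By monotone coupling, $\nu^+(e^{AM})/\nu^-(e^{AM})\to1$ for each $A$. This ratio is the mean, under $\nu^-$ tilted by $e^{AM}$, of the density $d\nu^+/d\nu^-$ on $4b$. That density is bounded and increasing, and depends only on the spins of $\partial(4b)$. Given the innermost plus circuit in $2b\setminus b$, its mean is at least $\varphi_+$, defined as in (F5) with $S=b$. So (F4) and (F1) give $\lim\varphi_+\le1$. Symmetrically $\lim\varphi_-\ge1$. By (F5) the left side of (2.2) tends to $0$, which proves the claim.

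*Step 2.* Given $h$, sample $\sigma^\pm$ from $\mu^\pm_h$ as in (F5). Let $t=\theta\ell^{-7/4}$ and $7b\subset U$. Compare this experiment with the one in which the observations in $5b$ are deleted. The relative density is
$$w=\mathbb E_0\Big[\frac{\nu^0(Z)\,Z(\sigma^+)Z(\sigma^-)}{\nu^+(Z)\,\nu^-(Z)}\Big].$$
Here $Z$ involves only $5b$, and $\nu^0,\nu^\pm$ are $\mu,\mu^\pm$ tilted by the other observations.

As $\theta\to0$, (F3) shows that $\mu^\zeta(Z)\to1$ in every $L^p$, uniformly in the condition $\zeta$ outside $5b$. Negative moments stay bounded by Gaussian concentration. Indeed, $\log\mu^\zeta(Z)$ is convex in the standardized noise, and with probability at least $1/2$ it exceeds $-1$ and has gradient of norm at most $1$. Hence the mean of $|w-1|$, given everything outside $5b$, tends to $0$ uniformly.

In the modified experiment, explore $\mathcal C$ from $\partial D$ without entering $5b$. If it reaches $5b$, apply (2.2) to the conditional law. Returning to the original experiment, we get for small $\theta$
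$$\mathbb P(\mathcal C\cap b\ne\emptyset)\le3\varepsilon\,\mathbb P(\mathcal C\cap7b\ne\emptyset)+C_\varepsilon\mathbb EX.$$

*Step 3.* Sum this over a grid of squares $b$ and absorb the first term. The squares near $\partial U$ cost $O(\varepsilon\rho/\ell)$. A cluster that crosses $U$ meets at least $c\rho/\ell$ squares. With $\delta_y=\mu_h^+(\sigma_y)-\mu_h^-(\sigma_y)$, we obtain
$$\mathbb P(\mathcal C\cap I\ne\emptyset)\le C\varepsilon+C_\varepsilon\rho^{-1}\ell^{-7/8}\sum_U\mathbb E\delta_y\le C\varepsilon+C_{\varepsilon,\theta}\Big(t\sum_U\mathbb E\delta_y^2\Big)^{1/2}.$$

By Girsanov's theorem, the relative entropy of the observation process under $\mu$ with respect to that under $\mu^\pm$ is
$$\frac12\int_0^\infty\sum_U\mathbb E\big(\mu_h(\sigma_y)-\mu_h^\pm(\sigma_y)\big)^2dt.$$
It is bounded, by (F1). So $t\sum_U\mathbb E\delta_y^2\le C/\log A$ for some $t$ with $t\rho^{7/4}\in[\sqrt A,A]$. Now (F5) concludes the proof. ∎

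**Proof of Lemma 2.2:** We have $\nu(G\mid\bar h)=\nu(G\bar Z)/\nu(\bar Z)$, where $\bar Z=\mathbb E_0[Z\mid\bar h]=e^{\bar h\cdot\sigma-t|\bar\sigma|^2/2}$. Moreover
$$\mathbb E_0|\nu(GZ)-\nu(G\bar Z)|^2\le C\mu^{\otimes2}\big|e^{t\sigma\cdot\sigma'}-e^{t\bar\sigma\cdot\bar\sigma'}\big|.$$
The difference of the exponents tends to $0$ in $L^2$, because the two-point function converges as a Hilbert–Schmidt kernel. Exponential moments are bounded by (F3) and Jensen's inequality. Also $\mathbb P(\nu(Z)\le\delta)\le\delta$. This compares the first two quantities.

For the third it suffices that $e^X\to1$ in $L^1(\mu)$, where $X$ is $t|\bar\sigma|^2/2$ minus its mean. In $\mathrm{Var}\,X$, pairs of pieces at distance more than $\delta$ contribute $o(1)$, by the four-point formula in (F3). Closer pairs contribute $O(\delta^{3/2})$, by the Wick bound. So $X\to0$ in probability.

It remains to bound $\mu(e^{2X})$. Let $X'$ be the part of $X$ in a sufficiently small fixed square. The Wick bound compares $\mu(e^{8X'})$ with its Gaussian value, which is bounded in terms of the Hilbert–Schmidt norm. Colour these squares with four colours, then apply Hölder's inequality and (F1). ∎

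**Proof of Proposition 2.3:** The functions $u_\lambda=P_{\lambda D}u$ are bounded and form a backward martingale. Hence $\lambda\mapsto u_\lambda\in\mathbf H$ is continuous off a countable set. At a continuity point take $\lambda'<\lambda<\lambda''$ close together, and observe an annulus between $\lambda'D$ and $\lambda''D$.

By Lemma 2.1, $\mathbb E\,\mathrm{Cov}(u_{\lambda'},u_{\lambda''}\mid h)$ is small. So $u_\lambda$ is close to $\mathbb E[u_\lambda\mid h]$. By Lemma 2.2 it is then close to $\mathbb E[\mathbb E[u_\lambda\mid\bar h]\mid\sigma]$. This is a Gaussian convolution, hence a uniformly Lipschitz bounded function of finitely many variables $\Phi(g)$. ∎

In particular, the average of $P_{\lambda D}u$ over an interval of $\lambda$ always belongs to $\mathbf M$. So for each $\varepsilon$, one finite list of cylinder functions approximates all these averages with $\|u\|_1\le1$ to within $\varepsilon$, for large $\rho$.

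### 2.3 Averages of local functions

Tile the lattice by squares $b_x$, $x\in\mathbb Z^2$, of side $\ell$. Put $M_x=\ell^{-15/8}\sum_{b_x}\sigma_y$. For $K\ge1$ and large $n$, let
$$\psi_x=\frac{\mu(M_{x+ne_1}\mid\sigma_{Kb_x})}{\langle M_x,M_{x+ne_1}\rangle}.$$
This function is increasing and centred, and $\langle\psi_x,M_x\rangle=1$. By (2.1) it is bounded by $C_K$.

**Lemma 2.4.** *Fix $K$ and $\varepsilon$. Take $n$ large, then $L$ large, then $\ell$ large.*

*(a) For centred $u_x$ supported in $Kb_x$,*
$$\Big\|\sum_{|x|\le L}\big(u_x-\langle u_x,\psi_x\rangle M_x\big)\Big\|^2\le\varepsilon L^{7/4}\sum_x\|u_x\|^2 .$$

*(b) Let $u$ be increasing and supported in $Kb_0$, with $\|u\|\le C$ and $\langle u,M_0\rangle\ge\delta$. Then $\langle u,\psi_0\rangle\ge c(\delta,K)>0$.*

*(c) Let $S\Subset S'$ be fixed squares at scale $\rho$, with $S$ made of $L^2$ tiles. There is a constant $\kappa\asymp L^{-7/4}$ with the following property. For every $\xi$ outside $S'$ and every $v$ with $\mu^\xi(v)=0$, the function $\kappa\sum_x\mu^\xi(v\mid\sigma_{Kb_x})$ is within $\varepsilon\|v\|$, in $L^2(\mu^\xi)$, of*
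$$\Theta v=\rho^{-7/4}\sum_{y\in S}\mu^\xi(v\sigma_y)\big(\sigma_y-\mu^\xi(\sigma_y)\big).$$

**Proof:** (a) The averaging described after Proposition 2.3 does not change covariances with distant functions. So, at a cost $O(\varepsilon|x-y|^{-1/4})$ in (2.1), unit vectors supported in $Kb_x$ and $Kb_y$ can be replaced by translates of polynomials $p,p'$ in the field, taken from a finite list.

For these polynomials, (F3) gives the covariance $(\lambda(p)\lambda(p')+o(1))|x-y|^{-1/4}$, where $\lambda$ is linear and $\lambda(M_0)>0$. Indeed, the terms in which the first group of points has total sign $q$ carry the factor $|x-y|^{-q^2/2}$. Thus odd groups factorize at the stated order, and even groups have smaller covariance. Domination comes from (F3) and (2.1).

The function $u_x-\langle u_x,\psi_x\rangle M_x$ is uncorrelated with $M_{x+ne_1}$. Its polynomial therefore has $\lambda=O(\varepsilon)\|u_x\|$. Summing the covariances proves (a).

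(b) Centre $u$, and observe $b_0$ as in Section 2.2 with $t=\theta\ell^{-7/4}$. By FKG for $\mu_h$,
$$\langle u,\psi_0\rangle\ge\mathbb E_0\big[\mu(uZ)\mu(\psi_0Z)/\mu(Z)\big].$$
Removing the denominator costs at most $\|\psi_0\|_\infty\mathbb E_0|\mu(uZ)(\mu(Z)-1)|=O(\theta^{3/2})$. What remains is
$$t\sum_y\langle u,\sigma_y\rangle\langle\psi_0,\sigma_y\rangle+O(\theta^2)\ge\theta\delta/2-O(\theta^2),$$
since $\langle u,\sigma_y\rangle\ge0$ and $\langle\psi_0,\sigma_y\rangle\ge\ell^{-1/8}/2$. Take $\theta$ small.

(c) Let $v'$ be the density of $v\mu^\xi$ with respect to $\mu$ on a square between $S$ and $S'$. Put $u_x=\mu(v'\mid\sigma_{Kb_x})$. By (F1), $\mu^\xi(v\mid\sigma_{Kb_x})=u_x(1+O(L^{-1/8}))$.

By (2.1), centred local functions satisfy $\|\sum w_x\|^2\le CL^{7/4}\sum\|w_x\|^2$. The duals of this bound and of (a) are
$$\sum\|u_x\|^2\le CL^{7/4}\|v\|^2,\qquad\sum\|u_x-\langle v',M_x\rangle\psi_x\|^2\le C\varepsilon L^{7/4}\|v\|^2.$$
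Apply the two direct bounds once more. Up to a constant and a small error, $L^{-7/4}\sum_x\mu^\xi(v\mid\sigma_{Kb_x})$ equals $\|\psi_0\|^2L^{-7/4}\sum_x\mu^\xi(vM_x)M_x$. Hilbert–Schmidt convergence of the two-point function lets us replace tiles by sites. The constant is fixed by centring. ∎

### 2.4 Detectors

A *cell* is an open dyadic square $Q$ of lattice side $\ell_Q\ge\ell_0$. Thus adjacent cells are separated by a line of sites. A *tiling* is a finite family of disjoint cells in which touching cells have sides in ratio at most $2$. Let $\Omega$ be the interior of the union of their closures, and $\xi$ the configuration outside $\Omega$. Let $d(Q,Q')$ be the graph distance between cells.

Fix a small $\gamma$. The *core* of $Q$ is $(1-\gamma)Q$. For a configuration $y$ of the core put $\pi_y=P_Q1_y/\mu(y)$. A *detector* consists of functions $\phi_1,\dots,\phi_m$ supported in $(1-\gamma/4)Q$ such that
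$$\sum_i\phi_i=1,\qquad\phi_i\ge c,\qquad\big|\log(mP_Q\phi_i/\pi_{y_i})\big|\le\gamma$$
for some $y_1,\dots,y_m$. The constants $m,c,\ell_0$ depend only on $\gamma$.

Detectors exist. Let $\pi'_y$ be the average of $P_{\lambda Q}1_y/\mu(y)$ over $\lambda\in[1-\frac34\gamma,1-\frac23\gamma]$. It is bounded above and below, and $P_Q\pi'_y=\pi_y$. Its mean over $y\sim\mu$ is $1$. So for suitable samples $y_i$, the average $m^{-1}\sum\pi'_{y_i}$ is close to $1$ in $L^2$. By (F1), $P_Q$ turns small $L^2$ errors into small uniform errors. Hence $\phi_i=\pi'_{y_i}/\sum_k\pi'_{y_k}$ is a detector.

At scale $\ell_Q$ this detector belongs to $\mathbf M((1-\gamma/2)Q)$. Any good enough $L^2$ approximation with the allowed support is again a detector, after nearest-point projection onto $\{\sum\phi_i=1,\ \phi_i\ge c\}$.

Given $\sigma$, draw independent variables $Y_Q$ with $\mathbb P(Y_Q=i\mid\sigma)=\phi_{Q,i}(\sigma)$. Define the self-adjoint Markov operator
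$$\mathsf Kf=\mathbb E\big[\mathbb E[f\mid Y,\xi]\,\big|\,\sigma\big].$$
Let $\Delta_Q(f)$ be the supremum of $|\mathrm{Cov}(f,w\mid Y,\xi)|$ over $|w|\le1$ supported in the closed cells touching $Q$.

**Lemma 2.5.** *There is $\theta$, tending to $0$ with $\gamma$, such that for every tiling:*

*(a) $\|f-\mathsf Kf\|^2\le\mathbb E\,\mathrm{Var}(f\mid Y,\xi)\le C\sum_Q\mathrm V_{5Q\cap\Omega}(f)$. This also holds conditionally on $\xi$.*

*(b) $\mathbb E\,\Delta_Q(f)^2\le C\sum_{Q'}\theta^{d(Q,Q')}\mathrm V_{5Q'}(f)$.*

*(c) Let $|w|\le1$. Changing $\xi$ on a set $A$ disjoint from the support of $w$ changes $\mathbb E[w\mid Y,\xi]$ by at most $C\sum_Q\theta^{d(Q,A)}$. The sum is over the closed cells that meet the support of $w$.*

**Proof:** Fix $Y$ and $\xi$. The law of the spins on the lines between cells is proportional to $\mu^\xi\prod_QP_Q\phi_{Q,Y_Q}$. If each $P_Q\phi_{Q,i}$ is replaced by $\pi_{y_i}$, this becomes their law under $\mu^\xi$ with all cores pinned.

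The complement of the cores is a network of corridors of aspect ratio at least $c/\gamma$. Cut each corridor along its middle cross-section. This leaves disjoint stars. By (F2), the partition function of each star factorizes over its cross-sections up to a factor close to $1$.

We can therefore generate $\sigma$ from three kinds of latent variables:

- the configurations on the cross-sections;
- one uniform variable per star, used to sample the lines in that star;
- one uniform variable per cell, used to sample the cell given its boundary and $Y_Q$.

Their joint law has density $\exp\sum_ku_k$ with respect to a product measure. Each $u_k$ is uniformly small and involves boundedly many neighbouring variables.

Dobrushin's condition thus holds with an arbitrarily small constant. The heat-bath generator $\mathcal L=\sum_i(1-\mathbb E_i)$ of the latent variables has gap at least $1/2$. Moreover, for centred $w$,
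$$\mathrm{osc}_i(\mathcal L^{-1}w)\le C\sum_j\theta^{d(i,j)}\mathrm{osc}_jw$$
(see [Li, Chapter I]). Part (c) is Dobrushin's comparison estimate. For (a) use the gap. For (b) use $\mathrm{Cov}(f,w)=\sum_i\mathbb E\,\mathrm{Cov}_i(f,\mathcal L^{-1}w)$.

It remains to bound $\mathbb E\,\mathrm{Var}_if$. Resampling one latent variable changes $\sigma$ only inside some $5Q\cap\Omega$. After averaging over $Y$, both configurations have law $\mu^\xi$. Hence $\mathbb E\,\mathrm{Var}_if\le2\mathrm V_{5Q\cap\Omega}(f)$. ∎

If the number of cells is bounded, the conditional law given $Y$ has density bounded below. Then (a) gives
$$\mathrm V_\Omega(f)\le C\sum_Q\mathrm V_{5Q}(f).\tag{2.3}$$

## 3 The time scale

Put $\nabla_xf=f(\sigma^{x,+})-f(\sigma^{x,-})$. A *one-form* is a family $\eta=(\eta_x)$ with $\eta_x$ independent of $\sigma_x$. Its norm is given by $\|\eta\|^2=\frac12\sum_x\mu(c_x\eta_x^2)$. Then $\nabla^*\eta=\sum_x\sigma_xc_x\eta_x$, and $H=\nabla^*\nabla$ is minus the generator. Set
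$$\mathcal E_S(f)=\|1_S\nabla f\|^2,\qquad\mathcal E(f)=\|\nabla f\|^2,\qquad R_t=(1+tH)^{-1}.$$
Let $R_t^S$ be the resolvent when the spins outside $S$ are frozen. These resolvents preserve increasing functions.

Let $\tau(\rho)$ be the least constant such that $\mathrm V_{\Lambda_r}\le\tau(\rho)\mathcal E_{\Lambda_{2r}}$ for all $r\le\rho$. By (2.3), for fixed $S\Subset S'$ at scale $\rho$,
$$\tau(2\rho)\le C\tau(\rho),\qquad\mathrm V_S\le C\tau(\rho)\,\mathcal E_{S'}.\tag{3.1}$$
The second inequality also holds conditionally on the spins outside $S'$.

**Proposition 3.1.** *Let $G$ be a cylinder function with test functions supported in an open set $U$, and let $\varepsilon>0$. For large $\rho$ there is $\phi$ supported in $U$ with $\|\phi-G\|\le\varepsilon$ and $\mathcal E(\phi)\le C_{G,U,\varepsilon}/\tau(\rho)$. Moreover $\limsup_\rho\tau(\rho/L)/\tau(\rho)\to0$ as $L\to\infty$.*

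We state four lemmas and then prove them. Let $M=\Phi(1_{[0,1]^2})$. For small $\delta$, define $t_\delta(\rho)$ by $\langle M,R_{t_\delta}M\rangle=\delta$. Let $R_t^{[K]}G$ be the minimizer of $\|\phi-G\|^2+t\mathcal E(\phi)$ among functions $\phi$ supported in $\Lambda_{K\rho}$.

**Lemma 3.2.** *Let $G$ be $M$ or an increasing cylinder function. Then $R_t^{[K]}G$ is increasing. As $K\to\infty$ it tends to $R_tG$, uniformly in $t$ and $\rho$.*

**Lemma 3.3.** *Fix $g,\delta,\varepsilon$. Take $L$ large, then $\rho$ large. The variable $\Phi(g)$ at scale $L\rho$ is within $\varepsilon$ of a function supported near the support of $g$, whose energy is at most $C_{g,\delta}L^{-7/4}/t_\delta(\rho)$.*

**Lemma 3.4.** *Suppose that $\langle M,R_tM\rangle\to0$. Let $S$ be a square with boundary condition $\xi$, and let $f$ be bounded with $t\mathcal E_S^\xi(f)\to0$. Let $h\cdot\sigma=\Phi(g)$, where $g$ is a bounded family of step functions on a fixed grid, supported in a fixed compact subset of $S$. Then for every increasing cylinder function $G$ supported in $S$,*
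$$|\mathrm{Cov}_{\mu_h^\xi}(f,G)|\le2\|f\|_\infty\big(\mu_h^+(G)-\mu_h^-(G)\big)+o(1).$$

**Lemma 3.5.** *There is $C_0$ such that for each small dyadic $\eta$ there is $\delta$ with the following property. Let $\rho$ be large and dyadic, and tile $\Omega=\Lambda_{2\rho}$ by cells of side $\eta\rho$. Then for all $\xi$ and $f$,*
$$\mathrm V^\xi_{\Lambda_\rho}(f)\le\delta^{-1}t_\delta(\rho)\,\mathcal E^\xi_\Omega(f)+\eta\,\mathrm V^\xi_\Omega(f)+C_0\sum_Q\mathrm V^\xi_{5Q\cap\Omega}(f).$$

**Proof of Lemma 3.2:** Multiply the rates outside $\Lambda_{K\rho}$ by $N$. The new dynamics is attractive and reversible. By monotone convergence of forms and tail triviality, its resolvent tends to $R_t^{[K]}$ as $N\to\infty$.

Start the new and the old dynamics from the same sample of $\mu$. Both can be coupled to stay between the stationary dynamics in $\Lambda_{K\rho}$ with minus and plus boundary conditions. At every time, their values of $G$ therefore differ in $L^1$ by at most $\mu^+(G)-\mu^-(G)\le CK^{-1/8}$. Fourth moments are bounded, so they are also close in $L^2$. ∎

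**Proof of Lemma 3.3:** Choose $K$ so that $u=R^{[K]}_{t_\delta}M$ satisfies $\langle u,M\rangle\ge\delta/2$. This function is centred and increasing, and $\mathcal E(u)\le C/t_\delta$. Let $u_x$ be its translates. By Lemma 2.4(a,b), the function
$$\langle u,\psi_0\rangle^{-1}L^{-15/8}\sum_xg(x/L)\,u_x$$
approximates $\Phi(g)$. The supports of the $u_x$ have bounded overlap, which gives the energy bound. ∎

**Proof of Lemma 3.4:** Multiplying the upward rates by $e^{2h_x}$ gives attractive dynamics that are reversible for the tilted measures.

Let $\nu$ be $\mu$, $\mu_h$ or $\mu_h^\xi$, and let $R$ be its resolvent at some time $s$. Let $f'$ be bounded. Suppose that for every $A$, $s$ times the energy of $f'$ on $\{|\Phi(g^\pm)|\le A\}$ tends to $0$. This condition is unaffected by the tilt. We claim that, for every cylinder function $G'$,
$$\nu\big(f'(G'-RG')\big)\to0.\tag{3.2}$$

We may take $G'$ increasing, so that $u=RG'$ is increasing. Let $k$ be odd and continuous, zero on $[0,A]$, linear on $[A,A+1]$ and equal to $1$ beyond. Put
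$$F=\sum_\pm k(\Phi(g^\pm)),\qquad\chi=\prod_\pm\big(1-|k(\Phi(g^\pm))|\big).$$
Since $|\nabla\chi|\le\nabla F$ and $\nabla u\ge0$,
$$|\nu(f'\chi(G'-u))|=s|\mathcal E(f'\chi,u)|\le o(1)+\|f'\|_\infty\,s\,\mathcal E(F,u)=o(1)+\|f'\|_\infty\,\nu(F(G'-u)).$$
Letting $A\to\infty$ proves (3.2).

Choose $s\gg t$ with $s\mathcal E_S^\xi(f)\to0$. Let $v$ be the full-plane resolvent for $\mu_h$ at time $s$, applied to $G$. Then (3.2) applies to $v$, under $\mu$ and at time $t$. The gradient of any cylinder function $G'$ is dominated by that of a finite sum of translates of $M$. So FKG gives $\mathrm{Var}(R_tG')\le C\langle M,R_tM\rangle\to0$. Hence $v$ is uncorrelated with $\mathbf M$ under $\mu$.

Since $e^{\Phi(g)}(G-\mu_h(G))$ is a centred element of $\mathbf M$, we get $\mathrm{Cov}_{\mu_h}(v,G)\to0$. Thus $v$ is asymptotically constant under $\mu_h$.

The stationary dynamics for $\mu_h$ and $\mu_h^\xi$ both stay between those for $\mu_h^-$ and $\mu_h^+$. So the resolvent of $G$ for $\mu_h^\xi$ is within $\mu_h^+(G)-\mu_h^-(G)+o(1)$ of a constant in $L^1$. Apply (3.2) to $f$ under $\mu_h^\xi$. ∎

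**Proof of Lemma 3.5:** Otherwise there are $\delta\to0$, $\rho\to\infty$ and centred counterexamples $f$ with $\mathrm V^\xi_{\Lambda_\rho}(f)=1$. They are bounded in $L^2(\mu^\xi)$ and satisfy $t_\delta\mathcal E^\xi_\Omega(f)\to0$.

Use detectors belonging to $\mathbf M$. Then $\mathsf Kf$ is a polynomial in finitely many of them, with bounded coefficients. If $C_0$ is a large absolute constant, Lemma 2.5(a) gives a cylinder function $G$, supported compactly in $\Omega$, with $\|f-G\|\le1/10$.

Observe an annulus $U\Subset\Omega$ surrounding both $\Lambda_\rho$ and the support of $G$. We claim that $\mathbb E\,\mathrm{Cov}(f,G\mid h)$ can be made arbitrarily small. Truncating $f$ at height $N$ changes it by $O(1/N)$. Lemma 2.2 lets us replace $h$ by $\bar h$, which is tight in a finite-dimensional space. Lemma 3.4 bounds the covariance by the boundary influence. That influence is small by Lemmas 2.1 and 2.2.

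It follows that $\|G-\mathbb E[G\mid h]\|\le1/5$. So $f$ is within $3/10$ of a function of $\sigma_U$. This contradicts $\mathrm V^\xi_{\Lambda_\rho}(f)=1$. ∎

**Proof of Proposition 3.1:** Put $\bar t(\rho)=\max_{r\le\rho}t_\delta(r)$. We first absorb the middle term of Lemma 3.5, as in L. Simon's covering lemma.

Given $f$, let $V^*$ be the largest value of $\mathrm V_b(f)$ over squares $b$ with $2b\subset\Lambda_{2\rho}$. By (2.3), each $\mathrm V_b(f)$ is bounded by $C_1$ times a sum of $C_1$ terms $\mathrm V_{b'}(f)$, where the $b'$ have dyadic side and $4b'\subset2b$. Apply Lemma 3.5 to each $b'$, and use a trivial bound for squares of bounded size. This gives
$$V^*\le\big(C\bar t(\rho)+C_2\tau(\eta\rho)\big)\mathcal E_{\Lambda_{2\rho}}(f)+C_1^2\eta V^*,$$
where $C_1$ and $C_2$ do not depend on $\eta$. Fix $\eta$ with $C_1^2\eta\le1/2$ and $2C_2\eta\le1/2$. Then
$$\tau(\rho)\le C\bar t(\rho)+2C_2\tau(\eta\rho).$$

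Lemma 3.3 and the variational formula for the resolvent give $t_\delta(L\rho)\ge cL^{7/4}t_\delta(\rho)$, for large $L$ and then large $\rho$. Hence $\bar t(r)\le C(r/\rho)\bar t(\rho)$ for $r\le\rho$. Iterating the last display yields $\tau\le C\bar t$.

The maximum defining $\bar t(\rho/L)$ is attained at some $r\asymp\rho/L$. Lemma 3.3, applied from this $r$, approximates $\Phi(g)$ at scale $\rho$ with energy at most $CL^{-7/4}/\tau(\rho/L)$. By (3.1) and Lipschitz composition, this proves the first assertion. Applying (3.1) to an approximant of $M$ gives $\tau(\rho)\ge cL^{7/4}\tau(\rho/L)$, which proves the second. ∎

## 4 Locality of the limiting energy

From now on scales are dyadic. We replace $\mathbb Z^2$ by a dyadic torus, so that all operators are matrices. The torus is so large that, in each fixed rescaled space-time window, its stationary process is at total variation distance $o(1)$ from the one in the plane.

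We multiply all rates by $\tau(\rho)$ and write $R=R_1$. Put $T(r)=\lim\tau(r\rho)/\tau(\rho)$. As $r\to0$, we have $T(r)\ge cr^C$ and $T(r)\to0$.

Let $\mathbf D$ be the ultraproduct for the squared norm $\|u\|^2+\mathcal E(u)$. Let $\mathbf N$ be the kernel of the natural map $\mathbf D\to\mathbf H$, and let $\mathbf F=\mathbf N^\perp$. Thus $\mathbf F$ consists of the representatives of least energy. The kernel of $R$ on $\mathbf D$ is $\mathbf N$. So by the spectral theorem, $R_\varepsilon$ tends strongly to the projection onto $\mathbf F$ as $\varepsilon\to0$. Let $\mathbf H_0$ be the closure of $\mathbf F$ in $\mathbf H$.

All the arguments below also apply to *vector-valued* functions $u=(u_j)$. Here $j$ runs over the integer points of the rescaled torus, and squared norms are summed over $j$. In component $j$, a set $S$ means $S+j$.

**Lemma 4.1.** *Let $S\Subset S'$ be squares. A scalar function in $\mathbf D$ supported in $S$ belongs to $\mathbf M(S')$. The space $\mathbf M$ is contained in $\mathbf H_0$ and is invariant under every $R_t$.*

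**Proof:** Tile an intermediate square by cells of side $r$, with detectors in $\mathbf M$. By Lemma 2.5(a), $\|u-\mathsf Ku\|^2\le CT(r)$. Since $\mathsf Ku$ is bounded, $u$ is approximated by its truncations, so we may assume that $u$ is bounded. Lemma 2.5(c) then makes the dependence of $\mathsf Ku$ on $\xi$ negligible as $r\to0$. This proves the first assertion. The others follow from it, Proposition 3.1 and Lemma 3.2. ∎

### 4.1 Smoothing and cutting off

Fix $\gamma$ so that $\theta$ is small compared with the doubling constant in (3.1). By Proposition 3.1, detectors can be chosen with
$$\mathcal E(\phi_{Q,i})\le C/T_Q,\qquad T_Q=\tau(\ell_Q)/\tau(\rho).$$
For a function $F$ of $(Y,\xi)$ put $\mathsf LF=\mathbb E[F\mid\sigma]$. Inside $Q$,
$$\nabla\mathsf LF=\sum_iG_{Q,i}\nabla\phi_{Q,i},\qquad G_{Q,i}=\mathsf L\big(F|_{Y_Q=i}-F|_{Y_Q=1}\big),\tag{4.1}$$
and $G_{Q,i}$ does not depend on $\sigma_Q$. By (F1), $\mathcal E_Q(\mathsf LF)\le CT_Q^{-1}\sum_i\|G_{Q,i}\|^2$.

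For $F=\mathbb E[f\mid Y,\xi]$, changing $Y_Q$ changes $F$ by at most $C\Delta_Q(f)$. Hence
$$\mathcal E_Q(\mathsf Kf)\le CT_Q^{-1}\sum_{Q'}\theta^{d(Q,Q')}\mathrm V_{5Q'}(f).\tag{4.2}$$

The next lemma plays the role of De Giorgi's cutoff in the theory of $\Gamma$-convergence.

**Lemma 4.2.** *For squares $S\Subset S'$ there is a self-adjoint Markov operator $\mathsf K'$ with the following properties. Its range consists of functions supported in $S'$. It fixes functions supported in $S$. For $x\in S$ it commutes with $\nabla_x$ and with multiplication by $c_x$. If $S^\varepsilon$ is the $\varepsilon$-neighbourhood of $S$, then*
$$\mathcal E_{S^c}(\mathsf K'u)\le C\mathcal E_{S^\varepsilon\setminus S}(u)+C_\varepsilon\|u\|^2 .$$

**Proof:** Take the maximal dyadic squares whose side is at most $1/100$ of their distance to $S$. Keep those that have lattice side at least $\ell_0$ and meet a small fixed neighbourhood of $S$. They form a tiling. The spins outside it split into an inner part $\xi_{\rm in}$ and an outer part $\xi_{\rm out}$. Put
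$$\mathsf K'u=\mathbb E\big[\mathbb E[u\mid Y,\xi_{\rm in}]\,\big|\,\sigma\big].$$
The algebraic properties are immediate, provided $\ell_0$ exceeds the range of the rates.

By Lemma 2.5(c), not conditioning on $\xi_{\rm out}$ adds at most $CT_Q^{-1}\theta^{d(Q,\mathrm{out})}\|u\|^2$ to (4.2). These terms sum to $C\|u\|^2$. Summing (4.2) itself gives $C\sum_QT_Q^{-1}\mathrm V_{5Q}(u)$. For cells near $S$ use $T_Q^{-1}\mathrm V_{5Q}\le C\mathcal E_{10Q}$, noting that the squares $10Q$ have bounded overlap. The other cells are boundedly many, and contribute at most $C_\varepsilon\|u\|^2$.

Finally, differentiate at a site $x$ of $\xi_{\rm in}$ outside $S$. This produces a conditional mean of $\nabla_xu$ and a covariance with a bounded function of cells of side $O(\ell_0)$. The same bounds apply. ∎

**Lemma 4.3.** *Let $S\Subset S'$ be squares.*

*(a) If $u\in\mathbf D$ is supported in $S$, its projection on $\mathbf F$ has a representative supported in $S'$.*

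*(b) If $\phi\in\mathbf F$ is supported in $S$ and $\varepsilon>0$, there is $q\in\mathbf D$, supported in $S'$, such that for all $w$,*
$$|\mathcal E(\phi,w)-\langle q,w\rangle|\le\varepsilon\big(\mathcal E_{S'}(w)+\|w\|^2\big)^{1/2}.$$

**Proof:** (a) Write the projection as $\phi=u+w$ with $w\in\mathbf N$. Enlarge $S$ slightly, so that $\mathcal E_{S^\varepsilon\setminus S}(w)\to0$ as $\varepsilon\to0$. The function $\mathsf K'\phi=u+\mathsf K'w$ differs from $\phi$ by an element of $\mathbf N$. By Lemma 4.2 its energy is at most $\mathcal E(\phi)$. So it equals $\phi$ in $\mathbf D$.

(b) We have $\mathcal E(\phi,w)=\mathcal E(\phi,\mathsf K'w)$. Replace $\phi$ by $R_\delta\phi$ with $\delta$ small, and take $q=\mathsf K'HR_\delta\phi$. ∎

Now tile the whole torus by cells of dyadic side $r$, and write $\mathsf K_r$ for the operator $\mathsf K$. By Lemma 4.3(a) we may choose the detectors in $\mathbf F$. Indeed, the nearest-point projection of Section 2.4 does not increase their total energy, so it leaves their classes in $\mathbf D$ unchanged.

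By Lemma 2.5(a), (4.2) and the definition of $\tau$,
$$\|f-\mathsf K_rf\|^2\le CT(r)\mathcal E(f),\qquad\mathcal E(\mathsf K_rf)\le C\mathcal E(f).\tag{4.3}$$

### 4.2 Restriction to bounded regions

**Proposition 4.4.** *Let $S$ be a finite union of dyadic squares.*

*(a) If $F$ is bounded in $L^2$, then $\mathsf LF\in\mathbf F$. Each $u\in\mathbf F$ is a limit of convex combinations of the $\mathsf K_ru$, with $r$ arbitrarily small.*

*(b) For $u\in\mathbf F$ and $\varepsilon>0$ there is $Z\in\mathbf H_0$ such that, for all $w$,*
$$|\mathcal E_S(u,w)-\langle Z,w\rangle|\le\varepsilon\big(\mathcal E_S(w)+\|w\|^2\big)^{1/2}.$$

*(c) Let $f$ be scalar with bounded energy, and suppose that $\nabla f\perp\nabla\mathbf N$. Then $(1_{S+j}\nabla f)_j$ is a limit of forms $1_S\nabla u$ with $u\in\mathbf F$ vector-valued.*

**Proof:** Fix $r$. Given $\sigma$, the $Y_Q$ are independent. Bessel's inequality for the first two levels of the Hoeffding decomposition, together with (4.1), gives
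$$\sum_{Q,i}\big(\|G_{Q,i}\|^2+\mathcal E(G_{Q,i})\big)\le C_r\,\mathbb E\,\mathrm{Var}(F\mid\sigma).\tag{4.4}$$
Assume that the right side is bounded.

Apply Lemma 4.3(b) to $\phi_{Q,i}$, obtaining $q_{Q,i}$. The inequality also holds, with error $C\varepsilon$, under every boundary condition $\zeta$ outside $Q$. To see this, apply it to the density of $w\mu^\zeta$ with respect to $\mu$ on a square slightly smaller than $Q$.

Use this with $w-P_Qw$, and sum by means of (4.1). With $Z_Q=\sum_iG_{Q,i}(1-P_Q)q_{Q,i}$, we get
$$\Big|\mathcal E(\mathsf LF,w)-\Big\langle\sum_QZ_Q,w\Big\rangle\Big|\le C_r\,\varepsilon\,\mathcal E(w)^{1/2}.$$
The projections $P_Q$ commute, and $P_QZ_Q=0$. So for $Q\ne Q'$,
$$\langle Z_Q,Z_{Q'}\rangle=\langle(1-P_{Q'})Z_Q,(1-P_Q)Z_{Q'}\rangle.$$
By (F1), (3.1) and (4.4), the sum $\sum_QZ_Q$ is therefore bounded in $L^2$. Hence $\nabla\mathsf LF\perp\nabla\mathbf N$. Together with (4.3) and Mazur's lemma, this proves (a).

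For (b) we may take $u=\mathsf LF$. Then $Z=\sum_{Q\subset S}\sum_iG_{Q,i}q_{Q,i}$ works, and it has bounded energy by (4.4).

For (c), the functions $f-\mathsf K_rf$ lie in $\mathbf F$ and tend weakly to $0$. So it suffices to treat $\mathsf K_rf=\mathsf LF$. Let $F_j$ be $F$ minus its value when all $Y_Q$ with $Q\subset S+j$ are set to $1$. By Lemma 2.5(b), $\sum_j\|F_j\|^2$ is bounded. Take $u_j=\mathsf LF_j$. ∎

**Proposition 4.5.** *Let $g\in\mathbf H_0$. Let $S_\lambda$ be bounded regions with $S_\lambda\Subset S_{\lambda'}$ for $\lambda<\lambda'$. For all but countably many $\lambda$, the region $S=S_\lambda$ satisfies*
$$\langle g,R_t^Sg\rangle=\sup_{u\in\mathbf F}\big[2\langle g,u\rangle-\|u\|^2-t\mathcal E_S(u)\big]\qquad(t=1,2,\dots),\tag{4.5}$$
*and $R_t^Sg\to P_Sg$ as $t\to\infty$.*

We call such a region *generic* for $g$.

**Proof:** The inequality $\ge$ is the variational formula for $R_t^S$. For the converse take $S\Subset S_1\Subset S'$, where $S_1$ is a union of dyadic squares. Let $u=R_t^{S'}g$, and let $u_0$ be its projection on $\mathbf H_0$.

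The operator $\mathsf K_r$ is self-adjoint with range in $\mathbf F$. So $\mathsf K_ru=\mathsf K_ru_0\to u_0$ as $r\to0$. By (4.2), $\mathcal E_{S_1}(\mathsf K_ru)$ stays bounded. Hence there are convex combinations $u_n\to u_0$ such that $1_{S_1}\nabla u_n$ converges to some $\eta$.

By Proposition 4.4(b), $\langle\eta,\nabla v\rangle=\mathcal E_{S_1}(u,v)$ for all $v\in\mathbf F$. Thus $\|\eta\|^2\le\mathcal E_{S_1}(u)$, and the supremum is at least $\langle g,R_t^{S'}g\rangle$. This proves (4.5) at the continuity points of the monotone functions $\lambda\mapsto\langle g,R_t^{S_\lambda}g\rangle$.

As $t\to\infty$, $R_t^S$ tends strongly to a projection. By (3.1), this projection lies between $P_S$ and $P_{S''}$ for every $S''\Subset S$. So it suffices to take $\lambda$ to be also a continuity point of $\|P_{S_\lambda}g\|$. ∎

## 5 A Perron–Frobenius argument

### 5.1 A positive Hodge Laplacian

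One-forms are functions on the edges of the hypercube of configurations. On a square face spanned by sites $x,y$, put $d\eta=\nabla_x\eta_y-\nabla_y\eta_x$. At each corner of the face put $p(\sigma)=\mu(\sigma)c_x(\sigma)c_y(\sigma)$. Give the face the weight $w=\max(p(++),p(--))$. Define
$$\vec H=\nabla\nabla^*+d^*d,\qquad\vec R_t=(1+t\vec H)^{-1},\qquad\vec R=\vec R_1.$$
This is a discrete counterpart of the Helffer–Sjöstrand operator [HS]. For related choices of face weights, see [JM].

**Lemma 5.1.** *(a) $\vec R_t$ preserves positivity, and $\vec R_t\nabla=\nabla R_t$.*

*(b) Multiply $c_x$ by $1+sb_x$, where $|b_x|\le N$. Then $\vec R$ is analytic in $s$ near $0$, with bounds depending only on $N$. If $\|d\eta\|\to0$, the derivative of $\vec R\eta$ at $s=0$ is $-\nabla R\nabla^*b\,\vec R\eta$ in the limit.*

**Proof:** (a) Detailed balance and attractiveness give $p(+-)\ge w$ and $p(-+)\ge w$. In $\|\nabla^*\eta\|^2+\|d\eta\|^2$, the coefficient of a product of two distinct edges of a face is:

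- $2(p-w)$ if they meet at $++$ or at $--$;
- $2(w-p)$ if they meet at another corner;
- $-2w$ if they are parallel.

All three are nonpositive, which gives positivity of the resolvent. The intertwining follows from $d\nabla=0$.

(b) Let $m=1+sb$, and let $m^{(2)}=m_xm_y$ on faces. The perturbed operator is $\nabla\nabla^*m+m^{-1}d^*m^{(2)}d$. Its two terms have zero product in either order. So the resolvent is $R'+R''-1$, where
$$R'=1-\nabla(1+\nabla^*m\nabla)^{-1}\nabla^*m,\qquad R''=(m+d^*m^{(2)}d)^{-1}m.$$
By coercivity, both are uniformly bounded for small complex $s$. If $\|d\eta\|\to0$, then $R''\eta=\eta$ in the limit. Differentiating $R'=(1+\nabla\nabla^*m)^{-1}$ gives the formula. ∎

From now on one-forms are taken in the ultraproduct. Call $\eta$ *regular* if $\vec R_\varepsilon\eta\to\eta$ as $\varepsilon\to0$. For a vector-valued form, $|\eta|$ denotes the pointwise $\ell^2$ norm.

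**Lemma 5.2.** *If $\eta$ is regular, so is $|\eta|$. If $u\in\mathbf F$ and $\varphi$ is a continuous compactly supported function of position, then $\varphi\nabla u$ is regular.*

**Proof:** The first claim follows from $\langle|\eta|,\vec R_\varepsilon|\eta|\rangle\ge\langle\eta,\vec R_\varepsilon\eta\rangle$.

For the second, Proposition 4.4(a) reduces us to $\eta=1_Q\nabla\mathsf LF$. By (4.1), (4.4) and (F1), $\|d\eta\|$ is bounded. Put $v=\varepsilon R_\varepsilon\nabla^*\eta$. Then $\|v\|\le\sqrt\varepsilon\|\eta\|$ and $\mathcal E(v)\le\|\eta\|^2$. Splitting the resolvent as above gives
$$\langle\eta,(1-\vec R_\varepsilon)\eta\rangle\le\langle\eta,\nabla v\rangle+\varepsilon\|d\eta\|^2.$$
This tends to $0$ by Proposition 4.4(b). ∎

### 5.2 Positive harmonic forms

Let $f$ be a scalar function of bounded energy. Suppose that
$$\nabla f=\omega_1+\omega_2,\qquad\omega_i\ge0,\qquad\omega_1\wedge\omega_2=0,\qquad\vec R\omega_i=\omega_i.\tag{5.1}$$
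Let $\mathbf S_i$ be the closure of the vector-valued forms $\eta$ with $|\eta|\le N\omega_i$ for some $N$. Let $\mathbf W_i$ be the space of vector-valued $u\in\mathbf F$ with $\nabla u\in\mathbf S_i$. Note that $\mathbf S_1\perp\mathbf S_2$. Put $B=[-2,2]^2$.

The next proposition says that wherever $\omega_i$ is present, its support contains that of one fixed local form.

**Proposition 5.3.** *For each small $\delta>0$ there are squares $\tilde B\Subset\hat B\Subset B^*$ with $B\Subset B^*$, and vector-valued $a_1,a_2\ge0$ in $\mathbf H$ depending only on the spins $\xi$ outside $B^*$, with the following properties. Let $\eta=1_{\hat B}\nabla R^{\hat B}\Phi(1_{\tilde B})$.*

*(i) The closure of $1_{\hat B}\nabla\mathbf W_i$ contains a form lying between $(1-\delta)a_i\eta$ and $(1+\delta)a_i\eta$.*

*(ii) If $E=(E_j)$ are events depending on $\xi$, and $1_Ea_i=0$, then $1_E1_B\omega_i=0$.*

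*(iii) We have $1_{\tilde B}\eta\ne0$. On a neighbourhood of $\hat B$, the density of $\mu^\xi$ with respect to $\mu$ lies in $[1-\delta,1+\delta]$.*

*The same squares can serve for finitely many decompositions (5.1).*

**Proof:** Fix $i$ and write $\mathbf W=\mathbf W_i$. Let $\overline{\mathbf W}$ be its closure in $\mathbf H$, and $\mathbf W^\perp$ its orthogonal complement in $\mathbf F$.

*Step 1: perturbing the rates.* By positivity, $\mathbf S_i$ is invariant under every $\vec R_t$. It is a closed ideal of an $L^2$ space, so the projection $\pi$ onto its complement preserves positivity.

Perturb the rates as in Lemma 5.1(b). They remain attractive for both signs of $s$. For $0\le\zeta\in\mathbf S_i$, the function $s\mapsto\pi\vec R\zeta$ is therefore nonnegative, and it vanishes at $s=0$. So its derivative at $0$ vanishes. Hence the derivative of $\vec R$ maps $\mathbf S_i$ into itself.

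We apply this twice, for a bounded region $S$.

- Take $b=1_S$ and $\zeta=\nabla u$ with $u\in\mathbf W$. This gives $\nabla R\nabla^*1_S\nabla Ru\in\mathbf S_i$.
- Take $\zeta=\omega_i$, which has a representative with $\|d\omega_i\|\to0$. Take $b=\sum_j\epsilon_j1_{S+j}$ with independent signs, and run the same argument for forms with values in $L^2$ of the signs. This gives $(\nabla R\nabla^*1_{S+j}\omega_i)_j\in\mathbf S_i$.

If $w\in\mathbf D$ has $\nabla w\in\mathbf S_i$, then its projection $\lim R_\varepsilon w$ lies in $\mathbf W$. Also, $R\mathbf W$ is a dense subspace of $\mathbf W$. Pairing with $v\in\mathbf W^\perp$ in $\mathbf D$, we obtain for all $u\in\mathbf W$
$$\langle u,v\rangle=0,\qquad\mathcal E_S(u,v)=0,\qquad\langle1_S\omega_i,\nabla v\rangle=0.\tag{5.2}$$

For $g\in\overline{\mathbf W}$, a maximizing sequence in (4.5) can thus be taken in $\mathbf W$. Such a sequence converges to $R_t^Sg$, both in $\mathbf H$ and in the energy $\mathcal E_S$. So for $S$ generic for $g$,
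$$R^Sg\in\overline{\mathbf W},\qquad P_Sg\in\overline{\mathbf W},\qquad1_S\nabla R^Sg\in\overline{1_S\nabla\mathbf W}.\tag{5.3}$$

*Step 2: $\omega_i$ is locally a gradient.* Let $S=2B$. By (5.2), the orthogonal projection of $1_S\omega_i$ onto $\overline{1_S\nabla\mathbf F}$ lies in $\overline{1_S\nabla\mathbf W_i}\subset\mathbf S_i$. By Proposition 4.4(c), the two projections add up to $1_S\omega_1+1_S\omega_2$. Since $\mathbf S_1\perp\mathbf S_2$, each $1_S\omega_i$ equals its projection. Thus $1_S\omega_i=\lim1_S\nabla u_n$ with $u_n\in\mathbf W$.

Choose a square $B'$ between $B$ and $S$ that is generic for all $u_n$, and whose boundary carries none of their energy. By (5.3),
$$v:=R^{B'}\nabla^*1_{B'}\omega_i=\lim(1-R^{B'})u_n\in\overline{\mathbf W}.$$
We have $P_{B'}v=0$. Under any boundary condition $\zeta$ outside a larger square,
$$\mu^\zeta(v\sigma_y)=\langle1_{B'}\omega_i,\nabla R^{B'}\sigma_y\rangle^\zeta\ge0.\tag{5.4}$$

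*Step 3: proof of (i).* Take a unit square $\tilde B$ far from $B$. Then take a square $B^\circ$ much larger than their distance. By (F3) and (F1), there is a constant $c>0$ such that
$$\rho^{1/4}\mathrm{Cov}^\zeta(\sigma_y,\sigma_{y'})\in c\,[1-\delta,1+\delta]$$
for all $y\in B'$, $y'\in\tilde B$ and all $\zeta$ outside a square containing $B^\circ$. Enlarging $B^\circ$ if necessary, the density bound in (iii) holds on $3\tilde B$.

The conditional expectations in Lemma 2.4(c) are operators $P_{S_\lambda}$, with $S_\lambda=\lambda B^\circ\setminus(2/\lambda)b_x$ and $1<\lambda<2$. Only countably many tiles $b_x$ occur, so we can choose one $\lambda$ generic for all of them. By (5.3), $v'=\Theta v$ belongs to $\overline{\mathbf W}$, where $\Theta$ sums over $B'$.

Repeat this for $v'$, now summing over $\tilde B$ and using a larger outer square $B^*$. We obtain $v''\in\overline{\mathbf W}$. Define
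$$a_i=\mu^\xi\big(v\,\Phi(1_{B'})\big).$$
By (5.4) and the covariance estimate, $v''$ is a function of $\xi$ plus a linear combination of the spins in $\tilde B$. The coefficients lie in $c\,a_i\rho^{-15/8}[1-\delta,1+\delta]$.

Choose $\hat B$ between $\tilde B$ and $2\tilde B$, generic for $v''$. By attractiveness and (5.3), the form $c^{-1}1_{\hat B}\nabla R^{\hat B}v''$ proves (i).

*Step 4: proof of (ii) and (iii).* For a cylinder function $G$ and $\varepsilon\le1$, attractiveness gives
$$|\nabla R_\varepsilon^{B'}G|\le C\nabla R_\varepsilon^{B'}\Phi(1_{B'})\le C\varepsilon^{-1}\nabla R^{B'}\Phi(1_{B'})\quad\text{on }B'.\tag{5.5}$$
Suppose that $1_Ea_i=0$. By (5.4) and (5.5), $1_E1_{B'}\omega_i$ is orthogonal to $\nabla R_\varepsilon^{B'}(WG)$ for every $W\in\mathbf H$ depending only on $\xi$.

Each $u_n$ is a limit in $\mathbf H$ of finite sums of such products $WG$. Indeed, expand $\mathsf LF$ in the detectors of the cells meeting $B^*$, and use Lemma 4.1 and (F1). Moreover, $R_\varepsilon^{B'}u_n\to u_n$ in the energy $\mathcal E_{B'}$. This follows from Proposition 4.4(b), since $w=u_n-R_\varepsilon^{B'}u_n$ tends to $0$ in $\mathbf H$ and satisfies $\mathcal E_{B'}(w)\le\mathcal E_{B'}(u_n,w)$.

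Hence $1_E1_{B'}\omega_i$ is orthogonal to every $\nabla u_n$, and so to itself. This proves (ii).

Finally, Proposition 3.1 and Lemma 4.3 give a nonconstant $\phi\in\mathbf F$ supported inside $\tilde B$. By the same argument, $\nabla\phi$ is a limit of forms dominated by multiples of $\eta$. By (3.1), $\nabla\phi\ne0$. So $1_{\tilde B}\eta\ne0$. ∎

**Corollary 5.4.** *Under (5.1), there are events $E_j$, depending only on the spins outside $B+j$, such that*
$$\sum_j\|1_{B+j}(\omega_1-1_{E_j}\nabla f)\|^2\to0.$$

**Proof:** By (i), $a_i\eta\in\mathbf S_i$, so $a_1\eta\perp a_2\eta$. By (iii), $\langle a_1,a_2\rangle=0$. Let $E=\{a_1>a_2\}$. Then $1_Ea_2=0$ and $1_{E^c}a_1=0$. Apply (ii). ∎

## 6 Uniqueness of the scaling limit

### 6.1 A ratio limit theorem

Fix a scale $\rho$ and a second ultrafilter, along which $r\to0$. Let $f=R\Phi(1_S)$ for a square $S$, and put $\omega=\nabla f\ge0$.

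By Lemma 5.2, the regular forms are a closed sublattice of an $L^2$ space. So the closure of the regular forms dominated by multiples of $\omega$ can be written as $\{\varrho\omega:\varrho\in L^2(\mathbb Q)\}$, with $\|\varrho\omega\|^2=\mathbb Q(\varrho^2)$ for a finite measure $\mathbb Q$.

Let $\hat r$ be the dyadic number in $[10r,20r)$. Then $\hat r\rho$ is itself a scale, for the iterated limit: first in $\rho$, then in $r$. Let $A$ be $\mathbb Q$-measurable. The forms $1_A\omega$ and $1_{A^c}\omega$ are regular, and $T(\hat r)\to0$. So, after multiplying $f$ by $T(\hat r)^{-1/2}$, they satisfy (5.1) at the new scale.

We use the notation $\mathcal D_r$ on the lattice too, with $\mathrm V_{D(x,sr)}$ as the integrand. Let $\mathcal D_{r,j}$ be the part coming from $x\in\hat r([0,1]^2+j)$, and put $B_j=\hat r(B+j)$. By (3.1),
$$\mathcal D_{r,j}\le CT(r)\,\mathcal E_{B_j}.\tag{6.1}$$

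**Lemma 6.1.** *There is $\beta\in L^\infty(\mathbb Q)$, $\beta\ge0$, such that for every $\varrho\in L^2(\mathbb Q)$ and all functions $u_j$, in the iterated limit,*
$$\Big|\Big(\sum_j\frac{\mathcal D_{r,j}(u_j)}{T(r)}\Big)^{1/2}-\mathbb Q(\beta\varrho^2)^{1/2}\Big|\le C\Big(\sum_j\|1_{B_j}(\nabla u_j-\varrho\omega)\|^2\Big)^{1/2}.$$

**Proposition 6.2.** *The function $\beta$ is constant.*

**Proof of Lemma 6.1:** For a measurable set $A$, take events $E_j^A$ from Corollary 5.4. Define
$$m(A)=\lim\sum_j\mathcal D_{r,j}(1_{E_j^A}f)/T(r).$$
By (6.1), this does not depend on the choice of events, and $m\le C\mathbb Q$. For disjoint sets the events can be chosen disjoint, so $m$ is additive. Put $\beta=dm/d\mathbb Q$.

Let $\varrho=\sum_k\varrho_k1_{A_k}$ be simple. For $u_j=\sum_k\varrho_k1_{E_j^{A_k}}f$, both sides of the inequality vanish. The general case follows from (6.1), the triangle inequality and density. ∎

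**Proof of Proposition 6.2:** Suppose that $A_1=\{\beta\le m_1\}$ and $A_2=\{\beta\ge m_2\}$ both have positive measure, with $m_1<m_2$. Apply Proposition 5.3 at the new scale to the two decompositions defined by $A_1$ and $A_2$, using the same squares.

Let $a_i$ be the weight attached to $1_{A_i}\omega$. It is nonzero, by (ii). Restrict $j$ to a sparse periodic set on which $a_i\ne0$, so that the squares $\hat B+j$ are disjoint. Let $\varphi\ge0$ be continuous, supported inside $\hat B$ and equal to $1$ on $\tilde B$. Put
$$\zeta_i=\sum_ja_{i,j}\,\varphi_j\,\eta_j,$$
where $\varphi_j$ and $\eta_j$ are translates. By (iii), $\zeta_i\ne0$.

By (i), there are $u\in\mathbf D$, $\varepsilon>0$ and $N$ such that
$$\big\|\,|\varphi\nabla R_\varepsilon u|\wedge N1_{A_i}\omega-\zeta_i\big\|<2\delta\|\zeta_i\|.$$
This holds in the iterated limit. It therefore holds, for $i=1,2$, at some fixed value $r_0$ of $\hat r$, with the limit taken in $\rho$ only. Fix this value. By Lemma 5.2 at scale $\rho$, the first form is then regular. So it equals $\varrho_i\omega$, with $\varrho_i$ supported in $A_i$.

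Now let $r\to0$ again. Apply Lemma 6.1 with $\varrho=\varrho_i$ and the following functions. On a small square $B_k$ that meets the support of $\varphi_j$ and has centre $x_k$, take
$$u_k=\varphi_j(x_k)\,a_{i,j}\,R^{\hat B+j}\Phi(1_{\tilde B+j}),$$
where all these objects are the ones at scale $r_0\rho$. Elsewhere take $u_k=0$. We obtain
$$\Big|\Big(\lim\sum_k\frac{\mathcal D_{r,k}(u_k)}{T(r)}\Big)^{1/2}-\mathbb Q(\beta\varrho_i^2)^{1/2}\Big|\le C\delta\|\zeta_i\|,$$
with $C$ independent of $\delta$.

The weights $a_{i,j}$ depend only on spins outside $B^*+j$. By (iii), both the sum and $\|\zeta_i\|^2$ equal $\|a_i\|^2$ times a number independent of $i$, up to factors $1\pm\delta$. But $\mathbb Q(\beta\varrho_1^2)\le m_1\mathbb Q(\varrho_1^2)$ and $\mathbb Q(\beta\varrho_2^2)\ge m_2\mathbb Q(\varrho_2^2)$. Hence $\sqrt{m_2}-\sqrt{m_1}\le C\delta$, which is false for small $\delta$. ∎

### 6.2 Identification of the limit

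By Lemma 4.1, $e^{-tH}$ induces a strongly continuous symmetric Markov semigroup on $\mathbf M=L^2(\Phi^\infty)$. Its Dirichlet form is $\mathcal E$ on $\mathbf F\cap\mathbf M$, extended by $+\infty$. A function of zero energy is fixed by every $P_S$, by (3.1). It is then constant, by (F1). So the semigroup is mixing.

**Proposition 6.3.** *There is $\beta\in(0,\infty)$ such that, with $\mathcal D_r$ the continuum form of Section 1.2,*
$$\lim_r\frac{\mathcal D_r(u)}{T(r)}=\beta\,\mathcal E(u)\qquad\text{for all }u\in L^2(\Phi^\infty).\tag{6.2}$$

**Proof:** We first identify the lattice variances. For $u\in\mathbf M$ and a disc $D$, let $v(D)$ be the mean conditional variance of $u$ given $\Phi^\infty$ outside $D$. Clearly $\mathrm V_D(u)\le v(D)$.

Let $D''\Subset D'\Subset D$ be concentric. Approximate $u$ by sums of products of a cylinder function inside $D'$ and one outside, drawn from a fixed countable family. For all but countably many $D'$, Proposition 2.3 shows that $P_{D'}u$ is a function of the field outside $D''$. Thus
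$$v(D'')\le\mathrm V_D(u)\le v(D).$$
By monotonicity in the disc, the lattice and continuum integrals defining $\mathcal D_r$ agree over bounded sets of centres.

Next, no energy escapes to infinity. For $u\in\mathbf M$, the energy of $\mathsf K_ru$ outside a large square tends to $0$. For cylinder functions this follows from (4.2), and it extends by (4.4). By Proposition 4.4(a), the same is true of every $u\in\mathbf F\cap\mathbf M$. By (6.1), the two versions of $\mathcal D_r(u)$ then agree for such $u$.

Let $u=R_tG$, with $t\le1$ and $G$ a cylinder function supported in $S$. Then $|\nabla u|\le C_t\omega$. Lemma 6.1 with $u_j=u$, and Proposition 6.2, give (6.2) for this $u$. These families increase with $S$, so $\beta$ does not depend on $S$. They are dense in $\mathbf F\cap\mathbf M$. By (6.1), (6.2) holds on the whole domain.

Finally let $u\in\mathbf M$, and let $r'$ be dyadic with $r/40\le r'\le r/20$. By (4.2), $\mathcal E(\mathsf K_{r'}u)\le C\mathcal D_r(u)/T(r)$. If the limit in (6.2) is finite, weak compactness shows that $u\in\mathbf F$, with $\mathcal E(u)$ at most $C$ times that limit. This gives $\beta>0$, and proves (6.2) off the domain. ∎

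**Proof of Theorems 1.1 and 1.2:** Take two limiting forms $\mathcal E$ and $\mathcal E'$, coming from any two scales and any two choices of admissible rates. Apply (6.2) to both, with the same ultrafilter in $r$. The ratio $T(r)/T'(r)$ has a limit in $[0,\infty]$. Each form is densely defined and vanishes only on constants, so this limit is neither $0$ nor $\infty$. Hence $\mathcal E'$ is a constant multiple of $\mathcal E$.

The law of $\Phi^\infty$ is covariant under similarities [CGN1]. A similarity transforms $\mathcal D_r$ into $\mathcal D_{\lambda r}$ for some $\lambda>0$. Since (6.2) holds along every ultrafilter, the same argument shows that each similarity multiplies $\mathcal E$ by a positive constant. For a reflection the constant has square $1$. So it equals $1$ for all isometries.

Let $a\to0$ along any ultrafilter on any sequence. Take $\rho$ dyadic in $[1/a,2/a)$. Then $a\rho$ converges, so $\Phi^a$ and $\Phi$ differ asymptotically by a fixed dilation. In the limit, the autocorrelation of the magnetization of a square decreases strictly and continuously from $1$ to $0$. Hence $t_a/\tau(\rho)$ has a limit in $(0,\infty)$.

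After rescaling time by $t_a$, the limiting form is the unique multiple $\mathcal E^\infty$ of $\mathcal E$ for which the unit square has autocorrelation $1/2$ at time $1$. It depends neither on the ultrafilter nor on the rates.

The space $\mathbf M$ is invariant under the semigroup and under multiplication by cylinder functions. So all expectations $\mathbb E\prod_kG_k(\Phi^a_{t_k})$ of products of cylinder functions converge to those of the process $(\Phi_t)$ defined by $\mathcal E^\infty$. The one-time marginals are tight, by [CGN1]. This proves (i).

It also follows that $t_{a/\lambda}/t_a$ converges to the time at which $\Phi_t(1_{[0,\lambda]^2})$ has autocorrelation $1/2$. This limit is continuous and multiplicative in $\lambda$, so it equals $\lambda^z$ for some $z$. This proves (ii). It also identifies the constant attached to a dilation, which proves (iii).

For the original rates, the normalized magnetization of the unit square has energy $O(a^{7/4})$. Hence $z\ge7/4$.

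Finally, dividing (6.2) for $u$ by (6.2) for $u_0$ gives the same value along every ultrafilter in $r$. This proves Theorem 1.2. ∎
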